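\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\spn}{\operatorname{span}}
\newcommand{\cl}{\operatorname{cl}}

\title{Refined universality for monotone cellular automata}
\author{Claude}
\date{Autonomous unpublished manuscript}

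\begin{document}

\begin{abstract}
We prove that a critical $d$-dimensional monotone cellular automaton of resistance $r$ has critical probability $\Omega\big((\log_{(r-1)}n)^{-(d-r+1)}\big)$ on the torus $\Z_n^d$. This improves the exponent $d-1+o(1)$ of Balister, Bollob\'as, Morris and Smith, and is best possible for all $d$ and $r$. When $r=d$ we determine the critical probability of every model up to a constant factor, in terms of a computable parameter. This solves a problem of the same authors, and extends a two-dimensional theorem of Bollob\'as, Duminil-Copin, Morris and Smith to all dimensions.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

By the universality theorem of Balister, Bollob\'as, Morris and Smith~\cite{Lower,Upper}, every critical monotone cellular automaton in $d$ dimensions has a \emph{resistance} $r\in\{2,\dots,d\}$, and its critical probability on $\Z_n^d$ lies between two negative powers of $\log_{(r-1)}n$, the $(r-1)$-fold iterated logarithm of $n$. The theorem does not say which powers occur. In this paper we find the smallest possible order of the critical probability in each of these classes. In the class $r=d$ we find the order of the critical probability of every model.

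\begin{definition}
An \emph{update family} $\U$ is a finite collection of finite non-empty subsets of $\Z^d\setminus\{0\}$, called \emph{rules}. A subset $D$ of $\Z^d$ or $\Z_n^d$ is \emph{closed} if $x\in D$ whenever $x+X\subset D$ for some rule $X$. The \emph{closure} $[A]$ is the smallest closed set containing $A$.
\end{definition}

One obtains $[A]$ by declaring the sites of $A$ (the \emph{seeds}) infected, and repeatedly infecting any site $x$ for which some $x+X$ is infected. We take $A$ to be $p$-random, so that each site is a seed independently with probability $p$. The \emph{critical probability} $p_c(\Z_n^d,\U)$ is the infimum of those $p$ for which $[A]=\Z_n^d$ with probability at least $1/2$.

The basic example is the $r$-neighbour model, whose rules are the sets of $r$ nearest neighbours of the origin. For $2\le r\le d$ it has resistance $r$, and its critical probability has order $(\log_{(r-1)}n)^{-(d-r+1)}$. This was proved in~\cite{AL,CC,CM,Sch}, and the constant was later found in~\cite{Hol,BBDM}. Arbitrary update families were first considered by Bollob\'as, Smith and Uzzell~\cite{BSU}. In two dimensions, Bollob\'as, Duminil-Copin, Morris and Smith~\cite{BDMS} determined the order of $p_c$ for every critical family. In higher dimensions the best general lower bound has been
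\[
p_c(\Z_n^d,\U)\ge\big(\log_{(r-1)}n\big)^{-(d-1+o(1))},
\]
which is the main theorem of~\cite{Lower}. For $r\ge3$ this exponent is larger than that of the $r$-neighbour model. Our first theorem closes the gap.

\begin{theorem}\label{thm:A}
Let $\U$ be a critical $d$-dimensional update family with resistance $r$. There is a constant $c=c(\U)>0$ such that, for all large $n$,
\[
p_c(\Z_n^d,\U)\ge\frac{c}{\big(\log_{(r-1)}n\big)^{d-r+1}}.
\]
\end{theorem}

Thus, up to a constant factor, no model of resistance $r$ percolates more easily than the $r$-neighbour model.

One would also like to know the exponent of each individual family. For $r<d$ it is uncomputable in general, by a result announced in~\cite{Lower,Upper}. For $r=d$ those papers pose its determination as an open problem, and in~\cite{Upper} the answer is expected to be computable. When $d\ge3$ it has been known only for particular families, such as the $d$-neighbour model and the anisotropic models of van Enter and Fey~\cite{vEF} and Blanquicett~\cite{Bl}. Our second theorem solves the problem, and also gives the logarithmic correction.

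\begin{theorem}\label{thm:B}
Let $d\ge3$ and let $\U$ be a $d$-dimensional update family with resistance $d$. There is a positive integer $\alpha$ such that either
\[
(a)\quad p_c(\Z_n^d,\U)=\Theta\bigg(\frac{1}{\log_{(d-1)}n}\bigg)^{1/\alpha}
\qquad\text{or}\qquad
(b)\quad p_c(\Z_n^d,\U)=\Theta\bigg(\frac{(\log_{(d)}n)^2}{\log_{(d-1)}n}\bigg)^{1/\alpha}.
\]
Both $\alpha$ and the case that holds can be computed from $\U$.
\end{theorem}

The same dichotomy for $d=2$ is the theorem of~\cite{BDMS}, and both forms of threshold appear in~\cite{vEF,Bl}.

In Section~\ref{sec:def} we define the parameter that decides $\alpha$ and the case. In Section~\ref{sec:outline} we state a precise form of Theorem~\ref{thm:B} and outline the proofs. The lower bounds are proved in Sections~\ref{sec:trees}--\ref{sec:lower}, and the upper bound in Sections~\ref{sec:zono} and~\ref{sec:upper}. The proofs do not use the estimates of~\cite{Lower,Upper}.

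\section{The resistance and the difficulty of an update family}\label{sec:def}

Fix an update family $\U$. A \emph{rule vector} is an element of a rule. Let $R_0$ be an integer with $\diam(X\cup\{0\})\le R_0$ for every rule $X$, and let $B_\rho$ be the closed Euclidean ball of radius $\rho$ about the origin. The letters $c,C$ denote positive constants that may change from line to line and never depend on $p$, which is always sufficiently small. We write $\exp_{(k)}$ for the $k$-fold iterated exponential. We shall often use the following observation, which holds because a translate of a rule has diameter at most $R_0$.

\smallskip
\noindent\textbf{Separation.} \emph{If $D$ is closed and the sets $[D\cup Z_i]\setminus D$ are at pairwise distance more than $R_0$, then $[D\cup\bigcup_iZ_i]=D\cup\bigcup_i[D\cup Z_i]$.}

\subsection{Flags}
Growth on a face of a face of a droplet is described by a flag.

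\begin{definition}
A \emph{flag} is a sequence $F=(u_1,\dots,u_j)$ of orthonormal vectors in $\R^d$, where $0\le j\le d$. Put $|F|=j$, $F_i=(u_1,\dots,u_i)$, $W_F=\{u_1,\dots,u_j\}^\perp$ and $\Lambda_F=\Z^d\cap W_F$. Order the cosets of $\Lambda_F$ in $\Z^d$ lexicographically by $(\ip{x}{u_1},\dots,\ip{x}{u_j})$, and let $\HH_F$ be the union of the cosets below $\Lambda_F$. The flag is \emph{stable} if $\HH_F$ contains no rule, or equivalently if $\HH_F$ is closed.
\end{definition}

Initial segments of stable flags are stable. A \emph{hemisphere of $F$} is a set of the form $\{u\in W_F:\|u\|=1,\ \ip{u}{\e}>0\}$, where $\e\in W_F\setminus\{0\}$ is its \emph{centre}.

\begin{definition}
Put $r(F)=0$ if $F$ is unstable, and $r(F)=1$ if $F$ is stable and $|F|=d$. Otherwise put $r(F)=1+\min_H\max_{u\in H}r(F,u)$, where $H$ ranges over the hemispheres of $F$. The \emph{resistance} $r(\U)$ is the value at the empty flag.
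\end{definition}

This is the definition of~\cite[Section~2]{Lower} in different notation. Indeed, for small $\eta>0$ the direction of $u_1+\eta u_2+\dots+\eta^{j-1}u_j$ is stable if and only if $F$ is, and the nested small spheres used there are homothetic to the unit spheres of the spaces $W_F$. The family $\U$ is critical if and only if $2\le r(\U)\le d$, by~\cite[Lemma~2.7]{Upper}.

Call $F$ \emph{free} if no flag of length $d$ that extends $F$ is stable. The next definition generalizes both the difficulty and the notion of balance of~\cite{BDMS}.

\begin{definition}\label{def:kappa}
The \emph{difficulty} $\kappa(F)$ of a flag with $|F|\le d-1$ is defined as follows.
\begin{itemize}
\item Let $|F|=d-1$. If $F$ is not free, then $\kappa(F)=\infty$. If $F$ is unstable, then $\kappa(F)=0$. Otherwise $\kappa(F)$ is the least size of a set $Z$ for which $[\HH_F\cup Z]\setminus\HH_F$ is infinite.
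\item Let $|F|=d-2$, and put $a=\min_H\max_{u\in H}\kappa(F,u)$. If $\kappa(F,u)\le a$ for all $u$ in some \emph{closed} semicircle of $W_F$, then $\kappa(F)=a$. Otherwise $\kappa(F)=a+1/2$.
\item If $|F|\le d-3$, then $\kappa(F)=\min_H\max_{u\in H}\kappa(F,u)$.
\end{itemize}
Here $H$ ranges over the hemispheres of $F$. We write $\kappa(\U)$ for the value at the empty flag.
\end{definition}

Only finitely many flags really matter. Call $F$ \emph{solid} if it is stable and $\Lambda_F=\{0\}$. Call it \emph{deficient} if $W_F$ is not spanned by rule vectors, and \emph{principal} if no $F_i$ with $i\ge1$ is deficient. There are finitely many principal flags, and their directions are rational. When $F$ is understood, we call a direction $u$ free, solid, and so on, if $(F,u)$ is.

\begin{lemma}\label{lem:structure}
Let $|F|\le d-1$.
\begin{itemize}
\item[$(a)$] If $F$ is solid, then $\kappa(F)=\infty$. If $F$ is free, then $\kappa(F)<R_0+1$. If $F$ is free and deficient, then $\kappa(F)<1$.
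\item[$(b)$] If $|F|\le d-2$, then every hemisphere of $F$ either consists of free directions or contains a solid one.
\item[$(c)$] Suppose that $F$ is principal, $|F|\le d-2$ and $\kappa(F)<\infty$. Then there is a hemisphere of $F$, with centre $\e_F\in\Lambda_F$, in which every direction is free and every principal direction $u$ has $\kappa(F,u)\le\kappa(F)$. If $|F|=d-2$ and $\kappa(F)$ is an integer, then we may require this of the closed semicircle.
\item[$(d)$] If $r(\U)=d$, then $1\le\kappa(\U)<\infty$.
\end{itemize}
\end{lemma}

\begin{proof}
$(a)$ Extensions of solid flags are solid, and extensions of free flags are free. Suppose that $F$ is free and stable of length $d-1$, and let $\pm u$ be the unit vectors of $W_F$. Each of $\HH_{F,u}$ and $\HH_{F,-u}$ contains a rule. Hence $W_F$ contains a rule vector, and $\HH_F$ together with $R_0$ consecutive points of $\Lambda_F$ infects all of $\Lambda_F$. This proves the first two claims.

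For the third we use induction on $\dim W_F$. A free flag with no rule vector in $W_F$ is unstable, and so has difficulty $0$. Otherwise take a rule vector $\e\in W_F$. Every direction in the hemisphere with centre $\e$ is then free and deficient, so $\kappa(F)\le1/2$.

$(b)$ If $(F,u,u',u'',\dots)$ is stable of length $d$, then every direction of $W_F$ close enough to that of $u+\eta u'+\eta^2u''+\cdots$ is stable, for small $\eta>0$. Choose one that is orthogonal to no non-zero vector of $\Lambda_F$.

$(c)$ The argument for $(b)$ shows that the non-free directions form a union of closed chambers of the arrangement cut out in $W_F$ by its rule vectors. Call a direction bad if it is not free, or if it is principal and $\kappa(F,u)>\kappa(F)$. By $(a)$ and $(b)$, an optimal hemisphere has no bad direction. The vectors $\e\in W_F$ with $\ip{\e}{u}\le0$ for all bad $u$ therefore form a non-zero rational polyhedral cone, which contains a non-zero lattice point. For the last claim, note that the set of bad directions is closed, so a closed semicircle that avoids it can be rotated to have a rational centre.

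$(d)$ By downward induction on $|F|$, the inequality $r(F)\ge d-|F|$ implies $\kappa(F)\ge1$. If $\kappa(\U)=\infty$, then every hemisphere contains a solid direction $u$, by $(a)$ and $(b)$. Such a direction has $r(u)=d$, and so $r(\U)=d+1$.
\end{proof}

\subsection{Growth next to a flag}
Call $F$ \emph{tame} if it is principal, $|F|\le d-1$, and $\kappa(F_i)\ge1$ for all $0\le i\le|F|$. A tame flag is stable, and if its length is at most $d-2$ then each of its hemispheres contains a stable direction. For principal $F$ the set $\HH_F\cup\Lambda_F$ is $\Z^d$ or a translate of $\HH_F$, because there is a lowest coset above $\Lambda_F$ when $|F|\ge1$.

\begin{lemma}\label{lem:finite}
Let $F$ be tame, let $Z$ be finite, and put $G=[\HH_F\cup Z]\setminus\HH_F$. Then $G$ meets finitely many cosets of $\Lambda_F$. If $|F|\le d-2$, then $G$ is finite.
\end{lemma}

\begin{proof}
We start with an observation. Let $(E,u)$ be a stable flag, and let $\Pi$ be a coset of $\Lambda_E$ above which only finitely many sites are ever infected. If $\ip{\cdot}{u}$ is bounded above on the initially infected sites of $\Pi$, then it is bounded above on all infected sites of $\Pi$. Indeed, every rule has an element outside $\HH_{E,u}$. So a newly infected site of $\Pi$ is either within distance $R_0$ of an infected site above $\Pi$, or is no further in direction $u$ than an earlier infected site of $\Pi$.

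Now use induction on $j=|F|$. The first claim is trivial if $j=0$. If $j\ge1$, put $E=F_{j-1}$. Since $\HH_F\subset\HH_E\cup\Lambda_E$, the second claim for $E$ shows that $G\setminus\Lambda_E$ is finite. By the observation, $\ip{\cdot}{u_j}$ is bounded on $G\cap\Lambda_E$. This proves the first claim.

Suppose that $j\le d-2$ and that $G$ is infinite. Let $\Pi$ be the highest coset of $\Lambda_F$ in which $G$ is infinite. By compactness, some finite set of stable directions meets every hemisphere of $F$. Applying the observation to each of them shows that $G\cap\Pi$ is bounded, a contradiction.
\end{proof}

The next lemma says that fewer than $\kappa(F)$ seeds have only a local effect, whereas $\kappa(F)$ seeds can start a periodic growth. Its two-dimensional counterparts are in~\cite{BDMS}.

\begin{lemma}\label{lem:local}
There is a constant $\rho$ such that the following hold for every free tame flag $F$ of length $d-1$.
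\begin{itemize}
\item[$(a)$] If $|Z|<\kappa(F)$, then $[\HH_F\cup Z]\subset\HH_F\cup(Z+B_\rho)$.
\item[$(b)$] There are a set $Z\subset B_\rho$ of size $\kappa(F)$ and a vector $y\in\Lambda_F\setminus\{0\}$ such that, for every $m\ge0$, the closure of $Z\cup\big(\{0,y,\dots,my\}+(\HH_F\cap B_\rho)\big)$ contains $my$.
\end{itemize}
\end{lemma}

\begin{proof}
It suffices to treat one flag $F$.

$(a)$ By induction on $|Z|$ and separation, we need only consider sets of bounded diameter. So if the claim fails, there are a fixed set $Z$ and sites $x_n$ such that $[(\HH_F-x_n)\cup Z]\setminus(\HH_F-x_n)$ has points arbitrarily far from $Z$. The coordinates $\ip{x_n}{u_i}$ take values in discrete sets. Pass to a subsequence along which the first $j$ of them are constant and the next, if there is one, tends to $\pm\infty$. Then $\HH_F-x_n$ converges pointwise to a set $D$ that is $\Z^d$ or a translate of $\HH_{F_j}$. The set $G=[D\cup Z]\setminus D$ is finite, by Lemma~\ref{lem:finite} if $j\le d-2$, and by the definition of $\kappa(F)$ if $j=d-1$. For large $n$ the sets $\HH_F-x_n$ and $D$ agree on $(G\cup Z)+B_{R_0}$. Then $(\HH_F-x_n)\cup G$ is closed and contains $Z$, a contradiction.

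$(b)$ Take $Z$ of size $\kappa(F)$ with $G=[\HH_F\cup Z]\setminus\HH_F$ infinite. By Lemma~\ref{lem:finite}, $G$ lies in finitely many lines parallel to $W_F$. Let $g$ be a generator of $\Lambda_F$ in whose direction $G$ is unbounded. Cut $\Z^d$ into slabs $S_i=S_0+iR_0g$ perpendicular to $g$. For large $i$, the part of $G$ beyond $S_i$ lies in $[\HH_F\cup(G\cap S_i)]$, and in particular $G\cap S_i\neq\emptyset$. The sets $(G\cap S_i)-iR_0g$ take finitely many values. Hence there are a finite non-empty set $Z'\subset G$ and a positive multiple $y$ of $g$ with $Z'+y\subset[\HH_F\cup Z']$.

For $x\in Z'$ we have $\HH_F-x\subset\HH_F$, so after translating $Z$ and $Z'$ we may assume that $0\in Z'$. For large $\rho$ we then have
\begin{equation}\label{eq:certificate}
0\in Z'\subset[Z\cup(\HH_F\cap B_\rho)]\qquad\text{and}\qquad Z'+y\subset[Z'\cup(\HH_F\cap B_\rho)].
\end{equation}
The claim follows by iteration.
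\end{proof}

In two dimensions the difficulty was shown to be computable by Hartarsky and Mezei~\cite{HM}. Lemma~\ref{lem:local} gives the same in general.

\begin{prop}\label{prop:compute}
If $r(\U)=d$, then $\kappa(\U)$ can be computed from $\U$.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:structure}, when the minima in Definition~\ref{def:kappa} are at least $1$ they are found by finitely many comparisons involving principal directions and rational chambers. Whether $\kappa(F)\ge1$ depends only on which flags are stable, so the tame flags can be listed. It remains to decide whether $\kappa(F)\le k$, for a free tame flag $F$ of length $d-1$.

If so, then~\eqref{eq:certificate} with $|Z|\le k$ is a finite certificate. If not, then for some $\rho$ the inclusion in Lemma~\ref{lem:local}$(a)$ holds whenever $|Z|\le k$. For a given $\rho$ this too is a finite check: by separation it is enough to consider sets of diameter at most $k(2\rho+R_0)$, and the patterns that $\HH_F$ makes in a ball of given radius can be listed. We search for both kinds of certificate at once.
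\end{proof}

\section{The main theorem, and an outline of the proof}\label{sec:outline}

If $r(\U)=d$, put $\alpha=\lfloor\kappa(\U)\rfloor$, which is a positive integer by Lemma~\ref{lem:structure}$(d)$. Call $\U$ \emph{balanced} if $\kappa(\U)=\alpha$, and \emph{unbalanced} if $\kappa(\U)=\alpha+1/2$. By Proposition~\ref{prop:compute}, the following theorem implies Theorem~\ref{thm:B}.

\begin{theorem}\label{thm:precise}
Let $r(\U)=d\ge3$. Then case $(a)$ of Theorem~\ref{thm:B} holds if $\U$ is balanced, and case $(b)$ holds if $\U$ is unbalanced, in each case with $\alpha=\lfloor\kappa(\U)\rfloor$.
\end{theorem}

\subsection{The lower bounds}
As in~\cite{Lower}, we choose a tree of stable directions and confine growth next to unions of half-spaces by `icebergs'. The tree, the icebergs, their weighted size and the device of weighting different levels differently are all adapted from that paper. We replace its hierarchies by one deterministic statement, Lemma~\ref{lem:iceberg}: a cluster of diameter $L$ contains order $L/\ell$ disjoint `witnesses' at any smaller scale $\ell$. The van den Berg--Kesten inequality then gains one exponential at each level of the tree.

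The improved exponent comes from the leaves, which are used in~\cite{Lower} only through their stability. A face in a leaf direction can advance only along a chain of clusters, each lying close to a translate of a fixed $(d-r+1)$-dimensional subspace through its predecessor. So in a box of side $L$ each link costs about $L^{d-r+1}p$ (Lemma~\ref{lem:chain}). This count is in the spirit of Lipschitz percolation~\cite{DDGHS} and of Toom contours~\cite{HS}. For unbalanced families we use the pair of opposite hard directions from~\cite{BDMS}, and icebergs whose shape depends on $p$.

\subsection{The upper bound}
We grow droplets face by face, by induction on the dimension, following Schonmann~\cite{Sch} and~\cite{Upper}. To reach the corners of a droplet, \cite{BSU,Upper} use polytopes with extra `quasi-stable' faces. We use zonotopes instead, for which the required property is almost immediate (Lemma~\ref{lem:face}). The exponent is decided on two-dimensional faces, where we use the two growth mechanisms of~\cite{BDMS}.

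We use two standard inequalities. Increasing events are positively correlated (Harris~\cite{Har}). An increasing event of probability $q$ has $m$ disjoint certificates with probability at most $q^m$ (van den Berg and Kesten~\cite{BK}).

\section{Bounding trees}\label{sec:trees}

From now on $\U$ is critical and $r=r(\U)$. Fix $\rho$ as in Lemma~\ref{lem:local}, and put $R=2\rho+R_0$. Fix $R_1\ge R_0(2\rho+3R_0)$, larger than the norms of the vectors $\e_F$ of Lemma~\ref{lem:structure}$(c)$, and put $Y=\Z^d\cap B_{R_1}$.

A set $D\subset\Z^d$ is an \emph{$F$-down-set} if $x\in D$ whenever $x+y\in D$ for some $y\in Y\setminus\HH_F$. Unions of $F$-down-sets are $F$-down-sets, and they are closed if $F$ is stable. Call a stable flag $F$ \emph{$a$-robust} if
\[
[D\cup Z]\subset D\cup(Z+B_\rho)\qquad\text{for every $F$-down-set $D$ and every $Z$ with $|Z|<a$.}
\]
Every stable flag is $1$-robust.

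\begin{lemma}\label{lem:robust}
A free tame flag $F$ of length $d-1$ is $\kappa(F)$-robust.
\end{lemma}

\begin{proof}
Let $|Z|<\kappa(F)\le R_0$. Infect sites one at a time, and suppose that $x$ is the first to be infected outside $D\cup(Z+B_\rho)$. Up to this time all infected sites outside $D$ lie in $Z+B_{\rho+R_0}$. Those joined to $x$ by steps of length at most $R_0$ are within distance $|Z|(2\rho+3R_0)\le R_1-R_0$ of $x$. Hence $x$ is in the closure of $Z\cup(D\cap(x+Y))$. As $x\notin D$, we have $D\cap(x+Y)\subset x+\HH_F$. Now Lemma~\ref{lem:local}$(a)$ gives $x\in Z+B_\rho$, a contradiction.
\end{proof}

\begin{definition}
A \emph{bounding tree} is a finite rooted tree, with all leaves at depth $r-1$, in which each vertex $t$ carries a stable flag $F_t$ and a vector $v_t$ with $\|v_t\|<1$. The root carries the empty flag and the zero vector, and the flag of a child extends that of its parent. Moreover:
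\begin{itemize}
\item[(T1)] For $y\in Y$, we have $\ip{y}{v_t}<0$ if and only if $y\in\HH_{F_t}$.
\item[(T2)] If $t$ is not a leaf, then the set $N_t$ of vectors of its children spans $\R^d$, and $v_t=\sum_{w\in N_t}\lambda_ww$ for fixed positive weights $\lambda_w$ with sum $1$.
\end{itemize}
\end{definition}

A finite set \emph{positively spans} $\R^d$ if every non-zero vector has positive inner product with one of its elements. The origin is then in the interior of its convex hull.

\begin{lemma}\label{lem:tree}
Let $\mathcal F$ be a set of stable flags that contains the empty flag. Suppose that, for each $F\in\mathcal F$ with $|F|\le r-2$, every hemisphere of $F$ contains some $u$ with $(F,u)\in\mathcal F$. Then there is a bounding tree in which each vertex $t$ of depth $j$ has a flag in $\mathcal F$ of length $j$, and
\begin{equation}\label{eq:generic}
v_t\perp W_{F_t}\qquad\text{and}\qquad\ip{y}{v_t}\ne0\quad\text{for all }y\in\Z^d\setminus\Lambda_{F_t}.
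\end{equation}
\end{lemma}

\begin{proof}
Suppose that $t$ has been constructed, with flag $F=(u_1,\dots,u_j)$ and $j\le r-2$. By compactness there is a finite set of directions $u$ with $(F,u)\in\mathcal F$ that meets every hemisphere of $F$. For each such $u$ and each $z\in\{\pm u_1,\dots,\pm u_j\}$ (or $z=0$ if $j=0$), give $t$ a child with flag $(F,u)$ and vector $v_t+\eta(u+z)$. The vectors $u+z$ positively span $\R^d$, which gives (T2). For $y\in W_F$ the inner product of $y$ with the new vector is $\eta\ip{y}{u}$. So (T1) holds for small $\eta>0$, and~\eqref{eq:generic} holds for all but countably many $\eta$.
\end{proof}

We call these trees \emph{standard}. Every tree that we use is either standard or obtained from a standard tree by changing the leaves, in a way that may depend on $p$.

\section{Icebergs}\label{sec:icebergs}

Fix a bounding tree. Let $t_0,\dots,t_k=t$ be the path from the root to a vertex $t$, and write $v_i=v_{t_i}$. A \emph{wall of type $t$} is a set
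\[
H=\bigcup_{i=1}^k\big\{x\in\Z^d:\ip{x}{v_i}\le a_i\big\},\qquad a_1,\dots,a_k\in\R.
\]
By (T1), it is an $F$-down-set for every flag $F$ extending $F_t$, and in particular it is closed.

From now on a set is \emph{connected} if any two of its points are joined by steps of length at most $R$ within the set. Let $H$ be closed. A finite set $K\subset\Z^d\setminus H$ is \emph{$H$-spanned} if it can be ordered so that each $x\in K$ either is a seed, or has $x+X$ contained in the union of $H$ and the earlier sites, for some rule $X$. A non-empty $H$-spanned set contains a seed. Its initial segments and its components are $H$-spanned, and $K\setminus H'$ is $H'$-spanned for every closed $H'\supset H$.

We also have the observation of Aizenman and Lebowitz~\cite{AL}:
\begin{itemize}
\item[(AL)] If $\ell\ge R$, then a connected $H$-spanned set of diameter at least $\ell$ has a connected $H$-spanned subset of diameter between $\ell$ and $4\ell$.
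\end{itemize}
To see this, take the first initial segment that has a component of diameter at least $\ell$.

\begin{definition}
An \emph{$\ell$-witness of type $t$} is a connected set $S$ that is spanned by a wall of type $t$ and satisfies the following. If $t$ is not a leaf, then $\diam S\ge\ell$, and we call $S$ an \emph{inner} witness. If $t$ is a leaf, then $\ip{\cdot}{v_t}$ varies by at least $\ell$ on $S$. The \emph{depth} of the witness is the depth of $t$.
\end{definition}

Being a witness is an increasing event that depends only on $A\cap S$.

Now fix a wall $H$ as above, with $t$ not a leaf, and put $a_0=0$. For $0\le j\le k$, an \emph{iceberg of level $j$} is a non-empty set
\[
J=\big\{x\in\R^d:\ip{x}{v_j}\ge a_j,\text{ and }\ip{x}{w}\le b_w\text{ for all }w\in N_{t_j}\big\},
\]
together with the numbers $b_w$. Its \emph{size} is $|J|=\sum_w\lambda_wb_w-a_j$. Let $J(s)$ be the iceberg obtained by adding $s$ to every $b_w$, so that $|J(s)|=|J|+s$. For $x\in J$ the numbers $b_w-\ip{x}{w}$ are non-negative, and by (T2) their weighted average is at most $|J|$. Hence
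\begin{equation}\label{eq:width}
|\ip{x-x'}{w}|\le|J|/\lambda_w\qquad\text{for all $x,x'\in J$ and $w\in N_{t_j}$.}
\end{equation}
In particular $\diam J\le C|J|$ if the children of $t_j$ are those of the standard tree, which is always so when $j<k$.

The following lemma is the deterministic core of the lower bounds. Its constant does not depend on the leaves.

\begin{lemma}\label{lem:iceberg}
Let $K$ be a connected $H$-spanned set, where $H$ is a wall of non-leaf type $t$ and depth $k$. Let $\ell\ge R$ and $m\in\mathbb N$. Then one of the following holds.
\begin{itemize}
\item[$(a)$] $K$ lies in an iceberg of size at most $C\ell m$.
\item[$(b)$] $K$ contains $m$ disjoint $\ell$-witnesses of depth at most $k+1$. Each of them that is not inner has as its type a child of $t$, and lies in an iceberg of level $k$ and size at most $C\ell m$.
\end{itemize}
\end{lemma}

\begin{proof}
Write $J^+=J(6\ell)$. We maintain a family of icebergs, each meeting $K$, that covers all the witnesses found so far. Initially it is empty. Its \emph{potential} is $\sum_JM^{k-\mathrm{level}(J)}|J^+|$, where $M$ is a large constant. The family is \emph{clean} if the sets $J^+$ are disjoint, and $\ip{\cdot}{v_i}>a_i+R$ on $J^+$ whenever $\mathrm{level}(J)<i\le k$.

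\smallskip
\emph{Cleaning.} Any family can be made clean without increasing the potential or uncovering a point of $K$, by repeating the following operations.

If $J_1$ and $J_2$ both have level $j$ and $x\in J_1^+\cap J_2^+$, replace them by the iceberg with parameters $\max\{b^1_w,b^2_w\}$. This maximum is at most $b_w^1+b_w^2+6\ell-\ip{x}{w}$. Since $\ip{x}{v_j}\ge a_j$, the new size is at most $|J_1|+|J_2|+6\ell$.

If $J_1$ has smaller level than $J_2$ and $J_1^+\cap J_2^+\ne\emptyset$, replace them by $J_2(6\ell+\diam J_1^+)$. This adds at most $C|J_1^+|$ to the size of $J_2$.

If $\mathrm{level}(J)<i$ and $\ip{x}{v_i}\le a_i+R$ for some $x\in J^+$, replace $J$ by the iceberg of level $i$ with parameters $\ip{x}{w}+\diam J^+$. Its size is at most $R+\diam J^+\le C|J^+|$.

For large $M$, none of these operations increases the potential. Each removes an iceberg or raises a level, so the process ends.

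\smallskip
\emph{Finding a witness.} Given a clean family, call a set \emph{controlled} if it has diameter less than $\ell$ or lies in some $J(2\ell)$. If $K$ is controlled, we stop. Otherwise take the first initial segment of $K$ with an uncontrolled component $K'$, and let $x$ be its last site. Every component of $K'\setminus\{x\}$ is controlled and within distance $R$ of $x$.

Suppose first that $K'$ meets no $J(2\ell)$. Then $\ell\le\diam K'\le4\ell$, so $K'$ is an $\ell$-witness of type $t$, disjoint from the earlier ones. We add to the family an iceberg of level $0$ and size $4\ell$ that contains it.

Suppose instead that $K'$ meets $J(2\ell)$, where $J$ has level $j$. Each component of $K'\setminus\{x\}$ that lies in some $J'(2\ell)$ forces $x\in J'(3\ell)$. As the sets $J'^+$ are disjoint, it follows that $x\in J(4\ell)$, and then that $K'\subset J^+$. By cleanness, $K'$ is spanned by the wall $H_j$ formed by the first $j$ half-spaces of $H$. Since $K'$ is uncontrolled, there are $w\in N_{t_j}$ and $x'\in K'$ with $\ip{x'}{w}>b_w+2\ell$. Let $S$ be the component of $x'$ in $K'\cap\{\ip{\cdot}{w}>b_w\}$.

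If $S=K'$, then $S$ is an $\ell$-witness of type $t$. Otherwise $S$ has a point with $\ip{\cdot}{w}\le b_w+R$. It is spanned by the wall $H_j\cup\{\ip{\cdot}{w}\le b_w\}$, so it is an $\ell$-witness whose type is a child of $t_j$. In both cases $S\subset J^+\setminus J$, so $S$ is disjoint from the earlier witnesses. We replace $J$ by $J^+$.

\smallskip
After each witness is found we clean the family. Each witness adds at most $10M^k\ell$ to the potential. If we find $m$ witnesses then $(b)$ holds, and if we stop earlier then $(a)$ holds.
\end{proof}

Since each witness contains a seed, we obtain an extremal lemma by taking $\ell=R$ and $m=|K\cap A|+1$ in a standard tree. Its statement does not involve the leaves.

\begin{cor}\label{cor:extremal}
For any set $A$ of seeds, a connected set $K$ that is spanned by a wall of non-leaf type satisfies $\diam K\le C|K\cap A|$.
\end{cor}

Let $Q_L=[-L,L]^d\cap\Z^d$. By (AL) and Corollary~\ref{cor:extremal}, an inner $\ell$-witness has at least $c\ell$ seeds within distance $4\ell$ of one of its seeds. Say that $Q_L$ is \emph{$\ell$-crowded} if there are at least $c\ell$ points of $A\cap Q_L$ within distance $4\ell$ of some point of $Q_L$. A union bound gives
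\begin{equation}\label{eq:crowded}
\mathbb P\big(Q_L\text{ is $\ell$-crowded}\big)\le|Q_L|\big((9\ell)^dp\big)^{c\ell}\le|Q_L|\,p^{c\ell/2}\qquad\text{for }R\le\ell\le p^{-1/(4d)}.
\end{equation}
If $Q_L$ is not $\ell$-crowded, then no subset of $A\cap Q_L$ gives rise to an inner $\ell$-witness.

\section{Chains and barriers}\label{sec:chains}

In this section we bound the probability of a witness of leaf type. For a leaf $t$, let $W_t$ be the span of $Y\cap W_{F_t}$, and let $\sigma_t$ be the least positive value of $\ip{y}{v_t}/R_1$ over $y\in Y$. By (T1) and the symmetry of $Y$, we have $\ip{y}{v_t}\ge\sigma_t\dist(y,W_t)$ for all $y\in Y\setminus\HH_{F_t}$. The same inequality therefore holds on the set $\mathcal C_t$ of all finite sums of such vectors.

\begin{lemma}\label{lem:chain}
There is a constant $C_1$, not depending on the leaves, with the following property. Let $t$ be a leaf whose flag is $a$-robust, where $1\le a\le R_0+1$. Let $C_1\le\ell\le p^{-1/(4d)}$, and let $L,\beta\ge1$ satisfy
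\[
\exp(C_1\beta)\cdot\max\big\{p,\ \sigma_t^{-d}L^{\dim W_t}p^a\big\}\le1.
\]
Then $Q_L$ contains an $\ell$-witness of type $t$ with probability at most $|Q_L|\exp(-\beta\ell/3)$.
\end{lemma}

\begin{proof}
Write $h=\ip{\cdot}{v_t}$ for the \emph{height}, and $W=W_t$, $\sigma=\sigma_t$. By~\eqref{eq:crowded}, the box $Q_L$ is $(\ell/4)$-crowded with probability at most $|Q_L|\exp(-\beta\ell)$. Suppose that it is not, and let $S\subset Q_L$ be a witness spanned by $H\cup\{h\le b\}$, where $H$ is a wall whose type is the parent of $t$.

Put $A'=A\cap S$, and call the components $K_i$ of $[H\cup A']\setminus H$ \emph{clusters}. Put $Z_i=K_i\cap A'$ and $n_i=|Z_i|$. Applying Corollary~\ref{cor:extremal} to $A'$, we see that the clusters are finite, with $n_i\ge1$ and $\diam K_i\le\min\{Cn_i,\ell/4\}$. Call $K_i$ \emph{heavy} if $n_i\ge a$.

Start with $D=\{h\le b\}$. As long as some heavy cluster $K_i$ not yet absorbed is within distance $R$ of $D$, \emph{absorb} it by replacing $D$ with $D\cup(K_i-\mathcal C_t)$. At the end $D\cup H$ is an $F_t$-down-set. Let $h^*=\max\{b,\sup_Dh\}$. We claim that
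\begin{equation}\label{eq:hstar}
h^*\ge b+\ell/2.
\end{equation}
For each cluster that was not absorbed, put $G_i=[D\cup H\cup Z_i]\setminus(D\cup H)$. If $K_i$ is at distance more than $R$ from $D$, then $D\cup H\cup K_i$ is closed, so $G_i\subset K_i$. Otherwise $K_i$ is not heavy, so $G_i\subset Z_i+B_\rho$ by robustness, and $h\le h^*+C$ on $G_i$. The sets $G_i$ are more than $R-2\rho=R_0$ apart, so by separation $S\subset D\cup\bigcup_iG_i$. Hence every component of $S\cap\{h>h^*+C\}$ lies in a cluster, and has diameter at most $\ell/4$. But $S$ is connected, and it has a point of height more than $b+\ell$. This proves~\eqref{eq:hstar}.

As $h\ge0$ on $\mathcal C_t$, the value $h^*$ is attained on an absorbed cluster. Tracing back the absorptions and relabelling, we find distinct heavy clusters $K_1,\dots,K_s$ such that $K_1$ is within distance $R$ of $\{h\le b\}$, each $K_{i+1}$ is within distance $R$ of $K_i-\mathcal C_t$, and $h^*$ is attained on $K_s$. Choose $x_i\in Z_i$. Then $x_i-x_{i+1}$ is within distance $C(n_i+n_{i+1})$ of $\mathcal C_t$, so
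\[
h(x_{i+1})-h(x_i)\le C(n_i+n_{i+1})-\sigma\dist(x_{i+1}-x_i,W).
\]
Summing and using~\eqref{eq:hstar}, we obtain
\begin{equation}\label{eq:chain}
C\sum_{i=1}^sn_i-\sigma\sum_{i=1}^{s-1}\dist(x_{i+1}-x_i,W)\ge\ell/2.
\end{equation}

Thus $A\cap Q_L$ contains disjoint sets $Z_i\ni x_i$, of size $n_i\ge a$ and diameter at most $\min\{Cn_i,\ell\}$, that satisfy~\eqref{eq:chain}. This statement does not mention the wall. We bound its probability by a union bound, weighting each term by the exponential of $\beta$ times the difference between the two sides of~\eqref{eq:chain}. The result is at most $\exp(-\beta\ell/2)\,|Q_L|\sum_{s\ge1}\mu^s\nu^{s-1}$, where
\[
\mu=\sum_{n\ge a}\big(C\min\{n,\ell\}\big)^{dn}p^n\exp(C\beta n)\qquad\text{and}\qquad\nu=\sum_{z\in Q_{2L}}\exp\big(-\beta\sigma\dist(z,W)\big).
\]
If $C_1$ is large, then each term of $\mu$ with $n>2a$ is at most $p^{n/2}$, and hence $\mu\le\exp(C\beta)p^a$. Also $1\le\nu\le C\sigma^{-d}L^{\dim W}$. So $\mu\nu\le1/2$, and the lemma follows.
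\end{proof}

The next lemma is needed only for unbalanced families. There we must stop growth along lines that are somewhat longer than $p^{-\alpha}$, so most lines do meet a heavy cluster. We use the rare lines that do not. Put
\[
\eps=p^{1/(4d)}.
\]

\begin{lemma}\label{lem:barrier}
Let $r=d\ge3$, and let $t$ be a vertex of depth $d-2$ with flag $F$. Suppose that $t$ has a child $t'$ with flag $(F,u)$ and vector $v_t+\eta\eps u$, where $\eta>0$ is a constant and $(F,u)$ is free and tame with $\kappa(F,u)\ge\alpha$. Let $u^*\ne\pm u$ be a unit vector in $W_F$, and let $L\le p^{-2\alpha}$.

For every large constant $\ell$ there is a constant $\xi>0$ such that, with probability at least $1-p^2$, the box $Q_L$ contains no $\ell$-witness of type $t'$ on which $\ip{\cdot}{u^*}$ varies by at most $\xi p^{-\alpha}\log(1/p)$.
\end{lemma}

\begin{proof}
Put $\ell_1=\ell/3$ and $h=\ip{\cdot}{v_{t'}}$. By~\eqref{eq:crowded}, at a cost of $p^3$ we may assume that $Q_L$ is not $\ell_1$-crowded. By~\eqref{eq:generic}, there is a constant $\delta\in(0,1)$ such that
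\begin{equation}\label{eq:delta}
|\ip{y}{v_t}|>3\delta\qquad\text{for all }y\in\Z^d\setminus\Lambda_F\text{ with }\|y\|\le\max\{R_1,10\ell_1\}.
\end{equation}
By a \emph{plane} or a \emph{line} we mean a translate of $W_F$ or $W_{F,u}$, respectively, by a lattice vector. The height $h$ is constant on lines, and consecutive lines in a plane differ in height by a constant multiple of $\eps$. A line is \emph{clear} for a set $A'$ if there is no set of $\alpha$ points of $A'$, of diameter at most $3\alpha R$, within distance $9\ell_1$ of the line.

Let $S\subset Q_L$ be an $\ell$-witness spanned by $H\cup\{h\le b\}$, where $H$ has type $t$, and put $A'=A\cap S$. We claim that in some plane no line with height in $(b,b+\delta]$ is clear for $A'$.

Suppose not. Choose such a clear line in every plane, and let $D$ be the set of sites that are strictly lower than the chosen line of their plane. Then $D$ contains every site with $h\le b$, and $h\le b+\delta$ on $D$. By~\eqref{eq:delta}, $D$ is an $(F,u)$-down-set. Since $h$ varies by at least $3\ell_1$ on $S$, the set $S\setminus D$ has a component of diameter at least $\ell_1$. By (AL), there is a connected $(H\cup D)$-spanned set $S'\subset S$ with diameter between $\ell_1$ and $4\ell_1$. Let $B$ be the ball of radius $5\ell_1$ about a point of $S'$.

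Suppose that a chosen line meets $B$. Split $A'\cap S'$ into components $Z_i$ with respect to steps of length at most $3R$. Since the line is clear, $|Z_i|<\alpha$ for each $i$. By Lemma~\ref{lem:robust} and separation, $S'\subset\bigcup_i(Z_i+B_\rho)$. These sets are more than $R$ apart, so $\diam S'\le3\alpha R+2\rho<\ell_1$, a contradiction.

So no chosen line meets $B$. Then the sites of a plane in $B$ lie either all in $D$ or all outside $D$. If $x\in B\cap D$ and $x'\in(B\cap\Z^d)\setminus D$, then they lie in different planes and $h(x)<h(x')+\delta$. By~\eqref{eq:delta}, this forces $\ip{x}{v_t}<\ip{x'}{v_t}$. Hence $D$ agrees in $B$ with a half-space $\{\ip{\cdot}{v_t}\le a'\}$. The union of $H$ with this half-space is a wall of type $t$, so $S'$ is an inner $\ell_1$-witness. This contradiction proves the claim.

Now suppose that $\ip{\cdot}{u^*}$ varies by at most $\omega=\xi p^{-\alpha}\log(1/p)$ on $S$. Then $S$ lies in a slab $\Sigma=\{i\le\ip{\cdot}{u^*}\le i+\omega+1\}$ with $i\in\Z$. By the claim, there are $c/\eps$ consecutive lines in a plane, all passing within distance $9\ell_1$ of $Q_L$, none of which is clear for $A\cap\Sigma$. There are $p^{-O(1)}$ choices for the slab and the lines.

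The lines are not perpendicular to $u^*$, so $\Sigma$ has at most $C\omega$ sites within distance $9\ell_1$ of each. By Harris's inequality, each line is clear with probability at least $(1-p^\alpha)^{C\omega}\ge\eps^{1/2}$, if $\xi$ is small. Lines more than $18\ell_1$ apart are clear independently. So for each choice the probability is at most $\exp(-c\eps^{-1/2})$, and the lemma follows.
\end{proof}

\section{The proof of the lower bounds}\label{sec:lower}

For $k\le r-2$, let $f_k(L)$ be the probability that $Q_{4L}$ contains an $L$-witness of depth at most $k$. We first show that a bound on $f_{r-2}$ is all that we need.

\begin{lemma}\label{lem:tower}
Let $\Psi(p)$ be continuous and tend to infinity as $p\to0$. Suppose that for all small $p$ there is an $L$ with $R\le L\le\Psi(p)^2$ and $f_{r-2}(L)\le\exp(-c\Psi(p))$. Then for all large $n$ there is a $p\le p_c(\Z_n^d,\U)$ with $\Psi(p)\le C\log_{(r-1)}n$.
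\end{lemma}

\begin{proof}
Put $\Psi_0=c\Psi(p)$ and $L_0=L$, and define $\Psi_{i+1}=\exp(\Psi_i/(4d))$ and $L_{i+1}=\Psi_{i+1}^2$. We claim that $f_{r-2-i}(L_i)\le\exp(-\Psi_i)$ for $0\le i\le r-2$. Suppose that this holds for some $i<r-2$, and put $k=r-2-i$. By (AL), the box $Q_{4L_{i+1}}$ contains an $L_i$-witness of depth at most $k$ with probability at most $|Q_{4L_{i+1}}|\exp(-\Psi_i)\le\exp(-1)$. By Lemma~\ref{lem:iceberg}, an $L_{i+1}$-witness of depth at most $k-1$ contains at least $cL_{i+1}/L_i\ge\Psi_{i+1}$ disjoint such witnesses. The claim for $i+1$ follows from the van den Berg--Kesten inequality.

Given large $n$, choose $p$ so that $\Psi_{r-1}=n$. Then $\Psi(p)\le C\log_{(r-1)}n$. If $[A]=\Z_n^d$, then the argument for (AL) gives a connected spanned subset of the torus with diameter between $L_{r-2}$ and $4L_{r-2}$. As $n$ is much larger than $L_{r-2}$, this set lifts to a witness of depth $0$ in $\Z^d$. Hence $[A]=\Z_n^d$ with probability at most $n^d\exp(-\Psi_{r-2})<1/2$.
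\end{proof}

\begin{prop}\label{prop:base}
Let $\theta\ge1/d$. Suppose that in some standard tree each leaf $t$ has a flag that is $a_t$-robust, for some $a_t\le R_0$ with $\theta\dim W_t\le a_t$. Then $p_c(\Z_n^d,\U)\ge c(\log_{(r-1)}n)^{-1/\theta}$ for all large $n$.
\end{prop}

\begin{proof}
Put $L=\xi p^{-\theta}$, where $\xi>0$ is a small constant, and put $\ell=p^{-1/(4d)}$. By~\eqref{eq:crowded} and Lemma~\ref{lem:chain} with $\beta=1$, the box $Q_{4L}$ contains an $\ell$-witness of some type with probability at most $\exp(-\ell/4)$. By Lemma~\ref{lem:iceberg}, an inner $L$-witness contains at least $cL/\ell$ disjoint $\ell$-witnesses. So $f_{r-2}(L)\le\exp(-cL)$ by the van den Berg--Kesten inequality. Now apply Lemma~\ref{lem:tower} with $\Psi(p)=p^{-\theta}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Apply Lemma~\ref{lem:tree} to the flags with $|F|\le r-1$ and $r(F)\ge r-|F|$. Every leaf has a $1$-robust flag and $\dim W_t\le d-r+1$. So Proposition~\ref{prop:base} applies with $\theta=1/(d-r+1)$.
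\end{proof}

\begin{proof}[Proof of the lower bounds in Theorem~\ref{thm:precise}]
Let $\mathcal F$ consist of the solid flags, the tame flags with $|F|\le d-2$ and $\kappa(F)\ge\kappa(\U)$, and the free tame flags with $|F|=d-1$ and $\kappa(F)\ge\lfloor\kappa(F_{d-2})\rfloor$. By Lemma~\ref{lem:structure}$(a)$ and $(b)$, this set satisfies the hypothesis of Lemma~\ref{lem:tree}. In the resulting tree each leaf either is solid, so that $W_t=\{0\}$, or is $\alpha$-robust with $\dim W_t=1$. Proposition~\ref{prop:base} with $\theta=\alpha$ gives the bound for balanced families.

Let $\U$ be unbalanced. We change the children of each vertex $t$ of depth $d-2$ whose flag $F=(u_1,\dots,u_{d-2})$ has $\kappa(F)=\alpha+1/2$. The remaining leaves are solid or $(\alpha+1)$-robust.

\smallskip
\emph{The new leaves.} By Lemma~\ref{lem:structure}, the directions of $W_F$ with difficulty at least $\alpha+1$ form a closed set. Some open semicircle avoids this set, but no closed one does. Hence both endpoints $\pm u^*$ of that open semicircle belong to the set, since otherwise we could rotate the semicircle slightly. Let $u'$ be a unit vector in $W_F$ perpendicular to $u^*$. Choose directions $u_+$ and $u_-$, with $\pm\ip{u_\pm}{u'}>0$, each of which is either solid, or free and tame with difficulty at least $\alpha$.

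For each sign, if $(F,\pm u^*)$ is free then it is tame and $(\alpha+1)$-robust, and we put $\theta_\pm=0$. Otherwise choose $\theta_\pm\in\{-1,1\}$ so that $(F,\pm u^*,\theta_\pm u')$ is stable. Give $t$ children with vectors $v_t+\eta b$, where $\eta$ is a small constant and $b$ ranges over
\[
\mathcal B=\big\{\pm u^*+\eps\theta_\pm u'+z:z\in\{u_1,-u_1,\dots,u_{d-2},-u_{d-2}\}\big\}\cup\{\eps u_+,\eps u_-\}.
\]
A child of the first kind has flag $(F,\pm u^*)$ if $\theta_\pm=0$, and $(F,\pm u^*,\theta_\pm u')$ otherwise. The last two children have flags $(F,u_+)$ and $(F,u_-)$. Then (T1) holds. Every new leaf $t'$ has $\sigma_{t'}\ge c\eps$, and $\sigma_{t'}\ge c$ if its flag is $(F,\pm u^*)$.

Multiply the $u'$-coordinate of each element of $\mathcal B$ by $1/\eps$. As $p\to0$, the resulting set converges to a set that positively spans $\R^d$. Hence (T2) holds with all weights at least $c$, and
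\[
|\ip{x}{u^*}|+\eps\|x\|\le C\max_{b\in\mathcal B}|\ip{x}{b}|\qquad\text{for all }x\in\R^d.
\]
By~\eqref{eq:width} and (T2), we have $|\ip{x-x'}{b}|\le C|J|$ for all $b\in\mathcal B$ and all $x,x'$ in an iceberg $J$ of level $d-2$ at $t$. So $\diam J\le C|J|/\eps$, and $\ip{\cdot}{u^*}$ varies by at most $C|J|$ on $J$.

\smallskip
\emph{The estimate.} Put $L=p^{-\alpha-1/2}$, and let $\ell$ be a large constant. Call a leaf \emph{special} if it has flag $(F,u_\pm)$ with $u_\pm$ free. Every other leaf $t'$ is of one of two sorts. Either $W_{t'}=\{0\}$ and $\sigma_{t'}\ge c\eps$, or its flag is $(\alpha+1)$-robust with $\dim W_{t'}=1$ and $\sigma_{t'}\ge c$. In both cases Lemma~\ref{lem:chain} applies to $Q_{4L}$ with $\beta=c\log(1/p)$.

Let $E$ be the event that $Q_{4L}$ contains an $\ell$-witness which either is not of special type, or is of special type and has width at most $\xi p^{-\alpha}\log(1/p)$ in the corresponding direction $u^*$. By~\eqref{eq:crowded} and Lemmas~\ref{lem:chain} and~\ref{lem:barrier}, we have $\mathbb P(E)\le p$ if $\xi$ is small.

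Apply Lemma~\ref{lem:iceberg} to an inner $L$-witness in $Q_{4L}$, with $m=\lfloor\xi'p^{-\alpha}\log(1/p)\rfloor$, where $\xi'$ is a much smaller constant. An iceberg of size at most $C\ell m$ has diameter at most $C\ell m/\eps<L$, so alternative $(b)$ holds. Each of the $m$ disjoint witnesses is a certificate for $E$. Hence
\[
f_{d-2}(L)\le p^m\le\exp\big(-cp^{-\alpha}\log^2(1/p)\big).
\]
Lemma~\ref{lem:tower} with $\Psi(p)=p^{-\alpha}\log^2(1/p)$ now gives the lower bound in case $(b)$.
\end{proof}

\section{Zonotopes}\label{sec:zono}

We turn to the upper bound. For a flag $F$, let $P_F$ be the Minkowski sum of the segments $[0,y]$ over all $y\in Y\cap W_F$. This is a polytope that is symmetric about the origin, and we write $\dim F$ for its dimension. A \emph{cell of type $F$ and size $\ell\ge1$} is a set $x+\ell P_F$ with $x\in\R^d$. For a unit vector $v\in\spn P_F$, the face of this cell that maximizes $\ip{\cdot}{v}$ is a cell of type $(F,v)$ and size $\ell$. We call these flags $(F,v)$ the \emph{faces} of $F$. We write $S^\circ$ for the relative interior of a convex set $S$.

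For $S\subset\R^d$, define
\[
\cl_F(S)=\Big[\big((S\cap\Z^d)+(Y\cap\HH_F)\big)\cup\big(A\cap(S+B_{R_1})\big)\Big].
\]
This is the set infected by the seeds near $S$ when the sites just below $S$ are given for free. An open cell $S^\circ$ of type $F$ is \emph{filled} if $S^\circ\cap\Z^d\subset\cl_F(S^\circ)$. Let $g_F(\ell)$ be the supremum, over cells of type $F$ and size $\ell$, of the probability that $S^\circ$ is not filled. We say that $F$ is \emph{fillable above $s$} if there is a constant $\gamma>0$ such that
\[
g_F(\ell)\le\exp(-\ell^\gamma)\qquad\text{for all }\ell\ge s.
\]
Here $s$ may depend on $p$. All these notions depend only on the sets $Y\cap W_F$ and $Y\cap\HH_F$, so there are in effect finitely many types. If $F$ is unstable then $g_F=0$. This includes every free flag with $\dim F=0$.

\subsection{Moving a cell}
The next lemma is our reason for using zonotopes.

\begin{lemma}\label{lem:face}
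Let $S$ be a cell of type $F$, let $\Phi$ be its face in direction $v$, and let $z\in\Phi^\circ$. If $y\in Y\cap W_F$ and $\ip{y}{v}<0$, then $z+y$ lies in $S$, in the relative interior of a face (possibly $S$ itself) that strictly contains $\Phi$. The same holds for the faces of $S+\R\e$, for any $\e\in Y\cap W_F$.
\end{lemma}

\begin{proof}
When $z$ is written as a point of the Minkowski sum, the summands $[0,\ell y]$ and $[0,-\ell y]$ contribute $0$ and $-\ell y$. As $\ell\ge1$, it follows that $z+2y\in S$. So every face that contains $z+y$ also contains $z$, and hence contains $\Phi$. Finally, $z+y\notin\Phi$. The proof for $S+\R\e$ is the same.
\end{proof}

Consider a moving cell $S_\lambda=x+\lambda\e+(\ell+\mu\lambda)P_F$, where $\e\in\spn P_F$, $\mu\ge0$ and $\lambda$ runs over an interval $[0,K]$. Let $S=\bigcup_\lambda S_\lambda$. A facet with outer normal $v$ is \emph{advancing} if $\ip{\e}{v}+\mu\max_{P_F}\ip{\cdot}{v}>0$. For a site $z\in S\setminus S_0$, let $\lambda(z)$ be the first time at which $z\in S_\lambda$, and let $\Phi(z)$ be the face of $S_{\lambda(z)}$ with $z\in\Phi(z)^\circ$. Then $\Phi(z)$ lies in an advancing facet. The \emph{rim} of $S_0$ is the set of its sites within distance $R_1$ of its relative boundary.

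\begin{lemma}\label{lem:move}
If $\Phi(z)^\circ$ is filled for every site $z\in S\setminus S_0$, then every such site lies in the closure of the union of $\cl_F(S)$ and the rim of $S_0$.
\end{lemma}

\begin{proof}
Treat the faces $\Phi(z)$ in order of increasing time and, at equal times, of decreasing dimension. Let $\Phi=\Phi(z)$ have type $(F,v)$. It suffices to show that $z'+y$ is already infected for all sites $z'\in\Phi^\circ$ and all $y\in Y\cap\HH_{F,v}$. If $y\in\HH_F$, then $z'+y\in\cl_F(S)$. Otherwise, by Lemma~\ref{lem:face}, $z'+y$ lies in the relative interior of a larger face of $S_{\lambda(z)}$. So it has been treated already, unless it lies in $S_0$. In that case it is in the rim, because $z'$ lies on an advancing facet and so is not in $S_0$.
\end{proof}

We use this lemma mostly in two ways. In a \emph{dilation}, the initial cell lies in the relative interior of the final one. In a \emph{sweep}, $\mu=0$. In a sweep the faces $\Phi(z)$ are \emph{front faces}, meaning that they have a type $(F,v)$ with $\ip{v}{\e}>0$.

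\begin{lemma}\label{lem:fill}
Let $\dim F\ge1$, and suppose that all faces of $F$ are fillable above $s$, where $s$ is at least a large constant. Let $N\ge s$. Suppose that, for every $x$, all sites of $x+sP_F$ lie in $\cl_F(x+NP_F)$ with probability at least $q$. Then $F$ is fillable above $(N/q)^4$.
\end{lemma}

\begin{proof}
Let $\ell\ge(N/q)^4$. In the dilation from $x+sP_F$ to $x+\sqrt\ell P_F$, some face $\Phi(z)^\circ$ is unfilled with probability at most $\sum_{j\ge s-1}Cj^d\exp(-j^\gamma)\le1/2$. So by Harris's inequality and Lemma~\ref{lem:move}, any cell $S'$ of size $\sqrt\ell$ has all its sites in $\cl_F(S')$ with probability at least $q/2$.

An open cell $S^\circ$ of size $\ell$ contains $c\sqrt\ell$ such cells whose $R_1$-neighbourhoods are disjoint. All of them fail with probability at most $\exp(-c\ell^{1/4})$. From each of them we can dilate to cover all the sites of $S^\circ$. These dilations use at most $C\ell^{d+1}$ faces, each of size at least $\sqrt\ell$, and a union bound completes the proof.
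\end{proof}

This already gives a crude bound for all free flags.

\begin{cor}\label{cor:crude}
A free flag $F$ with $\dim F=k\ge1$ is fillable above $\exp_{(k-1)}(p^{-C})$.
\end{cor}

\begin{proof}
The faces of $F$ are free. By induction they are fillable above $s$, where $s$ is a constant if $k=1$, and $s=\exp_{(k-2)}(p^{-C})$ otherwise. Apply Lemma~\ref{lem:fill} with $N=s$ and $q=p^{Cs^d}$, which is a lower bound on the probability that every site of a cell of size $s$ is a seed.
\end{proof}

\subsection{Tubes}
To do better we need to grow a cell using only its front faces. Fix a non-zero $\e\in Y\cap W_F$. A \emph{side face} of $F$ is a face $(F,v)$ with $v\perp\e$. An \emph{open tube of type $F$ and width $\ell$} is a set $U=(x+\ell P_F)^\circ+\R\e$. Let $\tau_F(\ell,N)$ be the supremum of
\[
\mathbb P\big(z\notin\cl_F(U\cap(z+B_N))\big)
\]
over all open tubes $U$ of type $F$ and width at least $\ell$, and all sites $z\in U$.

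\begin{lemma}\label{lem:nucleus}
Let $1\le s\le s'$ and $N\ge1$, and put $K=C(s')^dN$ for a large constant $C$. Suppose that $g_{F'}(s)\le\delta$ for every front face $F'$, that $\tau_{F'}(s,N)\le\delta$ for every side face $F'$, and that $K^2\delta$ is at most a small constant. Then for every $x$, with probability at least $p^{Cs^{\dim F-1}}$, all sites of $x+s'P_F$ lie in $\cl_F(x+s'P_F+[-K,K]\e)$.
\end{lemma}

\begin{proof}
The rim of $x+sP_F-K\e$ consists of seeds with probability at least $p^{Cs^{\dim F-1}}$. Sweep this cell to $x+sP_F+K\e$. If the faces that are used are filled, then we infect all sites $z\in x+sP_F+\R\e$ with $|\phi(z)|\le K/2$, where $\phi(z)=\ip{z-x}{\e}/\|\e\|^2$.

Now dilate this tube from width $s$ to width $s'$. At most $C(s')^d$ lattice lines parallel to $\e$ enter it. Each enters in the relative interior of a face of the tube, and this is an open tube of width at least $s$ whose type is a side face. Treat these faces in order of increasing time and then of decreasing dimension. By Lemma~\ref{lem:face}, each site $z$ of the current face is infected if the event in the definition of $\tau$ holds at $z$, and the earlier lines are infected on the range $\phi(z)\pm(N+R_1)$. So each face shortens the infected range by at most $N+R_1$ at each end. At the end the range $|\phi|\le K/4$ is infected, and it contains $x+s'P_F$.

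The two stages use at most $CK^2$ increasing events, each of which fails with probability at most $\delta$. The lemma follows by Harris's inequality.
\end{proof}

The side faces can themselves be handled using only front faces.

\begin{lemma}\label{lem:tube}
Suppose that all front faces of $F$ are fillable above $s_0$, where $s_0\ge1/p$. Then there is a constant $M$ such that $\tau_F(T^M,\exp T)\le\exp(-5dT)$ for all $T\ge s_0^M$.
\end{lemma}

\begin{proof}
We use induction on $\dim F$. A front face $(F,v,v')$ of a side face $(F,v)$ has the same type as the front face of $F$ in direction $v+\eta v'$, for small $\eta>0$. So the lemma holds for all side faces, if there are any, with some constant $M'$. We may assume that $M'\ge2/\gamma$, where $\gamma$ is an exponent that serves for all front faces. Let $M$ be much larger than $M'$, and put
\[
s=T^{1/(2d)},\qquad T'=s^{1/M'},\qquad s'=T^M/2,\qquad N=\exp T',\qquad\delta=\exp(-5dT').
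\]
Then Lemma~\ref{lem:nucleus} applies, with $K\le\exp(2T')$. Since $\log(1/p)\le s$, the probability that it gives is at least $\exp(-C\sqrt T)$.

Let $z$ be a site of an open tube $U$ of width at least $T^M$. By shrinking a cell towards $z$, we find a cell $S\subset U$ of size $s'$ that contains $z$. Apply Lemma~\ref{lem:nucleus} to the cells $S-jCK\e$ for $1\le j\le\exp(T/2)$. These trials are independent, and they take place in $U\cap(z+B_{\exp T})$. All of them fail with probability at most $\exp(-\exp(T/4))$.

The sweep from the furthest of these cells to $S$ uses at most $C(s')^d\exp T$ front faces, each unfilled with probability at most $\exp(-(s')^\gamma)\le\exp(-T^2)$. If all are filled and some trial succeeds, then $z$ is infected, by Lemma~\ref{lem:move}.
\end{proof}

\section{The proof of the upper bound}\label{sec:upper}

Let $r(\U)=d\ge3$. Put $\Psi=p^{-\alpha}$ if $\U$ is balanced, and $\Psi=p^{-\alpha}\log^2(1/p)$ if it is unbalanced.

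Call a flag $F$ with $1\le|F|\le d-1$ \emph{admissible} if it is free, $P_F$ spans $W_F$, and $F$ is either deficient, or principal with $\kappa(F_0)\ge\kappa(F_1)\ge\dots\ge\kappa(F)$. By Lemma~\ref{lem:structure}$(a)$, an admissible flag has $\kappa(F)\le\kappa(\U)$.

Suppose that $F$ is empty, or is admissible and stable with $|F|\le d-2$. We take $\e=\e_F$ if $F$ is principal, and otherwise we take $\e$ to be a rule vector in $W_F$. By Lemma~\ref{lem:structure} and its proof,
\begin{equation}\label{eq:front}
\text{all front faces of $F$ are free, and all front facets are admissible.}
\end{equation}
We now show by induction on the dimension that admissible flags are fillable at the right scale.

\begin{lemma}\label{lem:edge}
Let $F$ be admissible with $\dim F=1$ and $\kappa(F)\le a$. Then
\[
1-g_F(\ell)\ge\big(1-\exp(-c\ell p^a)\big)^C\qquad\text{for all }\ell\ge C.
\]
\end{lemma}

\begin{proof}
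We may assume that $F$ is stable, in which case it is tame. Take $Z$ and $y$ from Lemma~\ref{lem:local}$(b)$, and write $y=jg$, where $g$ generates $\Lambda_F$ and $j\ge1$. If an open cell of size $\ell$ contains any sites, then they are $x+g,\dots,x+ng$ for some $x\in\Z^d$ and $n\ge c\ell$.

For each residue class modulo $j$, there are $c\ell$ disjoint sets $x+ig+Z$ with $i$ in that class and $1\le i\le n/2$. One of them consists of seeds with probability at least $1-\exp(-c\ell p^a)$. By Harris's inequality, this happens for all $j$ classes with at least the stated probability. In that case Lemma~\ref{lem:local}$(b)$ shows that $x+ig$ is infected for all $n/2<i\le n$. As $F$ is free, some rule lies in $\HH_F\cup\{g,\dots,R_0g\}$. This rule infects the remaining sites in decreasing order of $i$.
\end{proof}

\begin{lemma}\label{lem:plane}
An admissible flag $F$ with $\dim F=2$ is fillable above $\exp(C\Psi)$.
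\end{lemma}

\begin{proof}
We may assume that $F$ is stable. By Corollary~\ref{cor:crude}, all its faces are fillable above $s'=p^{-C_2}$, for some constant $C_2>\alpha$. By Lemma~\ref{lem:fill}, it suffices to show that, with probability at least $\exp(-C\Psi)$, all sites of $x+s'P_F$ lie in $\cl_F(x+p^{-C}P_F)$. Put $a=\lfloor\kappa(F)\rfloor\le\alpha$. Every front edge has difficulty at most $a$.

Suppose first that $\U$ is unbalanced or that $a<\alpha$. Open tubes whose type is a side face are lines, so $\tau_{F'}(1,N)\le g_{F'}(cN)$ for each side face $F'$. Take $N=Cs'$, so that this is at most $\exp(-p^{-c})$, and the number $K$ in Lemma~\ref{lem:nucleus} is polynomial in $1/p$. Let $s=C_3p^{-a}\log(1/p)$, with $C_3$ large. By Lemma~\ref{lem:edge}, we have $g_{F'}(s)\le K^{-3}$ for every front face. So Lemma~\ref{lem:nucleus} gives probability at least $p^{Cs}\ge\exp(-C\Psi)$, as required.

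Otherwise $\U$ is balanced, $F$ is principal and $\kappa(F)=\alpha$. By Lemma~\ref{lem:structure}$(c)$, every edge $(F,v)$ with $\ip{v}{\e}\ge0$ is admissible. Consider the moving cell
\[
S_\lambda=x_0+\lambda M\e+(\ell+\lambda)P_F\qquad(0\le\lambda\le s'-\ell),
\]
where $M$ and $\ell$ are large constants and $x_0$ is chosen so that the last cell is $x+s'P_F$. As $M$ is large, every advancing edge has $\ip{v}{\e}\ge0$. The edges have rational directions, so in each unit interval of time only boundedly many advancing edges contain a site. By Lemma~\ref{lem:edge} and Harris's inequality, the probability that all sites of $S_0$ are seeds and all these edges are filled is at least
\[
p^C\prod_{j\ge1}\big(1-\exp(-cjp^\alpha)\big)^C\ge\exp(-Cp^{-\alpha}).
\]
The vertices of $S_\lambda$ are free, and so are always filled. Lemma~\ref{lem:move} completes the proof.
\end{proof}

\begin{lemma}\label{lem:higher}
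An admissible flag $F$ with $\dim F=k\ge2$ is fillable above $\exp_{(k-1)}(C\Psi)$.
\end{lemma}

\begin{proof}
The case $k=2$ is Lemma~\ref{lem:plane}, so let $k\ge3$, and assume that $F$ is stable. By~\eqref{eq:front}, all front faces are fillable above $s_0=\exp_{(k-2)}(C\Psi)$. For facets this is the induction hypothesis. For faces of smaller dimension it follows from Corollary~\ref{cor:crude}, since $\exp_{(k-3)}(p^{-C})\le s_0$.

Apply Lemma~\ref{lem:tube} with $T=s_0^M$, and put $s=\exp T$. The cell $x+sP_F$ has at most $Cs^d$ sites, and it lies in an open tube of width $2s\ge T^M$. So with probability at least $1/2$ all of its sites lie in $\cl_F(x+CsP_F)$. Moreover $s\ge\exp_{(k-2)}(p^{-C})$, so by Corollary~\ref{cor:crude} all faces of $F$ are fillable above $s$. By Lemma~\ref{lem:fill}, $F$ is fillable above $Cs^4$, which is at most $\exp_{(k-1)}(C'\Psi)$ for some constant $C'$.
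\end{proof}

\begin{proof}[Proof of the upper bounds in Theorem~\ref{thm:precise}]
Let $F$ be the empty flag. By~\eqref{eq:front}, Lemma~\ref{lem:higher} and Corollary~\ref{cor:crude}, all its front faces are fillable above $s_0=\exp_{(d-2)}(C\Psi)$. Let $M$ be given by Lemma~\ref{lem:tube}. Given large $n$, choose $p$ so that $n=\exp_{(d-1)}(C'\Psi)$, where $C'$ is large enough that $T=\log(n/3)\ge s_0^M$.

Since $\HH_F=\emptyset$, Lemma~\ref{lem:tube} says that, with probability at least $1-(n/3)^{-5d}$, a given site is infected by the seeds within distance $n/3+R_1$ of it. This ball embeds in the torus. By a union bound over sites, $[A]=\Z_n^d$ with probability tending to $1$. Hence $p_c(\Z_n^d,\U)\le p$, and solving $C'\Psi(p)=\log_{(d-1)}n$ for $p$ gives the upper bounds in cases $(a)$ and $(b)$.
\end{proof}

\end{document}
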